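\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hd}{\dim_{\textup{H}}}
\newcommand{\bd}{\dim_{\textup{B}}}
\newcommand{\ubd}{\overline{\dim}_{\textup{B}}}
\newcommand{\lbd}{\underline{\dim}_{\textup{B}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title{The dimensions of dissipative attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the upper box dimension of any compact invariant set of a volume-contracting $C^\infty$ diffeomorphism of $\R^d$ in terms of the entropies and contraction rates of its ergodic measures. No hyperbolicity or genericity is assumed. The bound equals both the Hausdorff and the box dimension for every non-trivial invariant continuum in the plane, and for every attractor of positive entropy of a dissipative flow in $\R^3$. In particular, the H\'enon and Lorenz attractors have a box dimension, which agrees with their Hausdorff dimension and is given by a variational formula. A holomorphic version gives the dimension of the backward Julia set of every dissipative complex H\'enon map.
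\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $C^\infty$ diffeomorphism between open subsets of $\R^d$. We call $f$ \emph{dissipative} on a compact set $K$ if $|\det Df(x)|<1$ for all $x\in K$. If $B$ is compact and $f(B)\subset\operatorname{int}B$, then
$$
\A=\bigcap_{n\geq0}f^n(B)
$$
satisfies $f(\A)=\A$ and is called an \emph{attractor}. The best known dissipative examples come from the H\'enon maps \cite{Henon} and from the time-one map of the Lorenz equations \cite{Lorenz}.

Invariant sets also arise in a second way. Let $d=2$, let $p$ be a saddle fixed point, and let $C$ be a compact arc of its unstable manifold with $p$ in its interior. The closure $F_C$ of the \emph{orbital set} $\mathcal O=\bigcup_{n\geq0}f^n(C)$ satisfies
$$
F_C=f(F_C)\cup C.
$$
This is the equation of an inhomogeneous attractor with condensation set $C$, except that $f$ is not a contraction. The strange attractors of Benedicks and Carleson \cite{BC} have this form.

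For a non-empty bounded set $K$, let $N_r(K)$ be the least number of balls of radius $r$ that cover it. Its upper and lower box dimensions, $\ubd K$ and $\lbd K$, are the upper and lower limits of $\log N_r(K)/\log(1/r)$ as $r\to0$. We write $\bd K$ when they agree, and $\hd K$ for the Hausdorff dimension. The basic problem for the sets above is to decide whether
\begin{equation}\label{mainq}
\hd K=\lbd K=\ubd K,
\end{equation}
and to express the common value in terms of the dynamics.

For systems of contractions, the usual approach is to bound the dimension using singular values and then ask when the bound is attained. Falconer \cite{Fal88} introduced the affinity dimension for this purpose. Burrell and Fraser \cite{BF} showed that the larger of the affinity dimension and $\ubd C$ bounds the upper box dimension of an inhomogeneous self-affine set. They also found, in the spirit of \cite{Fal92}, that connectedness can replace genericity. In the plane, under a separation condition, their bound is attained as soon as $C$ has a component which does not lie in a line. For nonlinear systems see \cite{FS,LPTX,Wu}. All of this work relies on uniform contraction or expansion, and even for self-affine sets the box dimension need not exist \cite{nobox}.

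Without uniformity, the standard estimate is that of Douady and Oesterl\'e \cite{DO}, extended to box dimension in \cite{CFT,Hunt}. For a non-trivial planar attractor it reads
\begin{equation}\label{DObound}
\ubd\A\leq1+\sup_\mu\frac{\lambda_1(\mu)}{|\lambda_2(\mu)|},
\end{equation}
where $\lambda_1\geq\lambda_2$ are the Lyapunov exponents and $\mu$ runs over the ergodic measures on $\A$. It is usually not sharp, since a single saddle can make the right-hand side close to $2$. Kaplan and Yorke \cite{KY} conjectured that the box dimension is typically the value of $1+\lambda_1/|\lambda_2|$ along a typical orbit. Young \cite{Young} found the dimension of ergodic measures on surfaces, but this does not determine the dimension of the attractor.

Exact formulae for invariant sets are known under uniform hyperbolicity, by work of McCluskey and Manning \cite{MM} on surfaces (see also \cite{PT}) and of Verjovsky and Wu \cite{VW} for complex H\'enon maps. Wolf \cite{Wolf} gave estimates for Julia sets without hyperbolicity, and geometric Lorenz attractors have Hausdorff dimension greater than two \cite{MPR}. The hyperbolic formula has long been applied heuristically to the H\'enon attractor \cite{AAC}. To our knowledge, neither this formula nor \eqref{mainq} has been proved for the classical H\'enon or Lorenz attractor. We prove both.

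The quantity which replaces the affinity dimension is defined as follows. Let $K$ be a non-empty compact set with $K\subset f(K)$, on which $f$ is dissipative. An ergodic invariant probability measure $\mu$ on $K$ has an entropy $h(\mu)$ and at least one negative Lyapunov exponent. Let $-\chi(\mu)$ be the negative exponent closest to zero, and put
$$
\tau(K)=\sup_{\mu}\frac{h(\mu)}{\chi(\mu)},\qquad s(K)=d-1+\tau(K).
$$
We also allow $f$ to be a biholomorphism between open subsets of $\C^d$, in which case we put $s(K)=2d-2+\tau(K)$. In both cases $\tau(K)>0$ if and only if $f$ has positive topological entropy on the invariant set $K_\infty=\bigcap_{n\geq0}f^{-n}(K)$.

\section{Results}

Our first result is the counterpart, for dissipative maps, of the upper bounds in \cite{Fal88,BF}.

\begin{theorem}\label{upper}
Let $f$ be a $C^\infty$ diffeomorphism between open subsets of $\R^d$, or a biholomorphism between open subsets of $\C^d$. If $f$ is dissipative on a non-empty compact set $K$ with $K\subset f(K)$, then
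$$
\ubd K\leq s(K).
$$
\end{theorem}

Ruelle's inequality \cite{Ruelle} says that entropy is at most the sum of the positive exponents. So Theorem \ref{upper} improves \eqref{DObound}, replacing $\lambda_1$ by $h$. If $|\det Df|\leq b$ in the plane and $h(\mu)>0$, the same inequality gives $\chi(\mu)\geq h(\mu)+\log(1/b)$, and we obtain an explicit estimate.

\begin{corollary}\label{explicit}
Let $K\subset\R^2$ be as in Theorem \ref{upper}. If $|\det Df|\leq b<1$ on $K$, and $h_{\rm top}$ is the topological entropy of $f$ on $K_\infty$, then
$$
\ubd K\leq s(K)\leq1+\frac{h_{\rm top}}{h_{\rm top}+\log(1/b)}.
$$
\end{corollary}

The next result shows that in the plane connectedness alone makes the bound exact. A \emph{continuum} is a non-empty compact connected set, and it is \emph{non-trivial} if it has more than one point.

\begin{theorem}\label{continua}
Let $f$ be a $C^\infty$ diffeomorphism between open subsets of $\R^2$, and let $K$ be a non-trivial continuum with $f(K)=K$ on which $f$ is dissipative. Then
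$$
\hd K=\bd K=1+\sup_\mu\frac{h(\mu)}{|\lambda_2(\mu)|},
$$
where the supremum is over the ergodic measures on $K$. In particular, $K$ has dimension greater than one if and only if $f|_K$ has positive topological entropy.
\end{theorem}

(A measure with two negative exponents has zero entropy, so the right-hand side is $s(K)$.) The theorem applies to every non-trivial connected dissipative attractor, such as the attractor of $(x,y)\mapsto(1-1.4x^2+y,\,0.3x)$ in H\'enon's trapping quadrilateral \cite{Henon}. It also applies to the set $F_C$ of the introduction, whenever this is compact and $f$ is dissipative on it. Thus the orbital set, which has Hausdorff dimension one, has box dimension $s(F_C)$. This should be compared with \cite[Corollary 2.5]{BF}.

If $K$ carries an SRB measure $\mu$, so that $h(\mu)=\lambda_1(\mu)>0$, then Theorem \ref{continua} decides when the box dimension takes the value proposed by Kaplan and Yorke. It does so precisely when $\mu$ maximises $h/\chi$.

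In other settings we replace connectedness by a condition which every attractor satisfies. Call $K$ \emph{saturated} if there is $\delta>0$ such that $K$ contains every point $y$ for which some $x\in K_\infty$ satisfies $|f^{-k}y-f^{-k}x|\leq\delta$ for all $k\geq0$.

\begin{theorem}\label{saturated}
Let $f$ and $K$ be as in Theorem \ref{upper}, with $K$ saturated and $\tau(K)>0$. Suppose that either
\begin{enumerate}
\item $f$ acts in $\R^2$ or in $\C^2$, or
\item $f$ is the time-one map of a $C^\infty$ vector field in $\R^3$.
\end{enumerate}
Then $\hd K=\bd K=s(K)$.
\end{theorem}

The vector field may have equilibria in $K$. The Lorenz equations with positive parameters have constant negative divergence, and their global attractor $\A$ contains every point with bounded backward orbit. Hence
$$
\hd\A=\bd\A=2+\sup_\mu\frac{h(\mu)}{|\lambda_3(\mu)|}
$$
for all parameters at which the entropy is positive. These include the classical ones \cite{GZ}. The same formula holds for any smaller attractor of positive entropy.

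For a polynomial $P$ of degree at least two and $0<|b|<1$, consider the H\'enon map $f(x,y)=(y,P(y)-bx)$ of $\C^2$. Let $K^-$ be the set of points with bounded backward orbit. If $\Delta$ is a large closed bidisc centred at the origin, then $f^{-1}(K^-\cap\Delta)\subset K^-\cap\Delta$ and all bounded orbits lie in the interior of $\Delta$, so $K^-\cap\Delta$ is saturated. Moreover, $K^-$ equals the backward Julia set $J^-=\partial K^-$, and the entropy is $\log\deg P$; see \cite{FM,Smillie}. This gives a formula which \cite{VW} established for hyperbolic maps.

\begin{corollary}
For every dissipative complex H\'enon map and every large bidisc $\Delta$,
$$
\hd J^-=\bd(J^-\cap\Delta)=2+\sup_\mu\frac{h(\mu)}{\chi(\mu)}.
$$
\end{corollary}

The estimate behind Theorem \ref{upper} is stable under perturbation. As a result, the dimension of a planar attractor varies continuously through all bifurcations, unless the attractor collapses to a point.

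\begin{proposition}\label{continuity}
Let $B$ be a continuum contained in an open set $U\subset\R^2$. On the space of $C^\infty$ embeddings $f:U\to\R^2$ which are dissipative on $B$ and satisfy $f(B)\subset\operatorname{int}B$, the function
$$
f\mapsto\max\Big\{1,\ \bd\bigcap_{n\geq0}f^n(B)\Big\}
$$
is continuous in the $C^\infty$ topology.
\end{proposition}

Most of the work lies in Theorem \ref{upper}. Its proof uses Yomdin's polynomial approximation \cite{Yomdin}, applied to curves of bounded distortion as in Burguet's work \cite{Burguet}. It also uses the observation of Buzzi, Crovisier and Sarig \cite{BCS} that a curve gains no entropy while it shrinks and then recovers its length. We prove the versions we need. The lower bounds are of a more familiar kind: for planar attractors they also follow from Katok's horseshoes \cite{KM} and \cite{MM}.

We do not claim that $s(K)$ is the dimension of an attractor of codimension greater than one, and our proof uses derivatives of all orders. This leaves the following open.

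\begin{question}
Does Theorem \ref{continua} survive in finite smoothness? What should replace $s(K)$ for attractors with several contracting directions?
\end{question}

\section{Proof of Theorem \ref{upper}}

Let $\K$ be $\R$ or $\C$ according to the case, and let $\kappa=\dim_\R\K$. Put $g=f^{-1}$, so that $g(K)\subset K$, and $t=\tau(K)$. We may assume $t<\kappa$, as otherwise $s(K)\geq\kappa d$. Fix $\Lambda_0\geq2$ and $\omega>0$ such that
$$
\|Dg\|<\Lambda_0,\qquad\|(Dg)^{-1}\|<\Lambda_0,\qquad|\det\nolimits_\K Dg|>e^{\omega d}\qquad\text{on }K.
$$
Then $\|Dg^n(x)\|\geq e^{\omega n}$ for $x\in K$. For a neighbourhood $V$ of $K$, let $V_n$ be the set of $y$ with $y,gy,\dots,g^ny\in V$.

We will estimate the volume of the set of points at which $\|Dg^n\|$ reaches about $1/r$ while the orbit is still near $K$. This set fills a substantial part of every $r$-ball centred in $K$. On the other hand, it meets each line in about $r^{-t}$ pieces of size $r$.

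\subsection{Preliminary lemmas}

\begin{lemma}\label{balls}
Let $0<\eps<\omega/2$ and let $V$ be a neighbourhood of $K$. There is $c>0$ such that, for all small $r$ and all $x\in K$, some $n\leq(3/\omega)\log(1/r)$ satisfies
$$
\vol\{y\in B(x,r)\cap V_n:\|Dg^n(y)\|\geq c/r\}\geq c\,(re^{-\eps n})^{\kappa d}.
$$
\end{lemma}

\begin{proof}
Choose $q\geq2$ with $\Lambda_0e^{-q\eps}\leq1/2$. Let $\rho\in(0,1)$ be small, so that in particular $V$ contains the closed $\rho$-neighbourhood of $K$ and its image under $g$. For $r<\rho$, define on the closed unit ball of $\K^d$
$$
\sigma_k(z)=g^k(x+re^{-\eps k}z),\qquad\|\sigma_k\|=\max_{1\leq j\leq q}\sup\|D^j\sigma_k\|.
$$
If $\|\sigma_k\|\leq\rho$, then $\sigma_k$ takes values in $B(g^kx,\rho)$, and $\sigma_{k+1}(z)=g(\sigma_k(e^{-\eps}z))$ is defined. Since $\|D\sigma_k(0)\|\geq re^{\omega k/2}$, there is a first $n\geq1$ with $\|\sigma_n\|>\rho$, and $n\leq(3/\omega)\log(1/r)$ for small $r$. Note that $B(x,re^{-\eps n})\subset V_n$.

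Let $a_k=\sup\|D^q\sigma_k\|$, so $a_0=0$. For $k<n$ the chain rule gives
$$
a_{k+1}\leq e^{-q\eps}(\Lambda_0a_k+c_1\rho^2)\leq a_k/2+c_1\rho^2,
$$
with $c_1$ depending only on $g$ and $q$. Hence $a_n\leq2c_1\rho^2$. By Taylor's theorem, $D\sigma_n$ is within $2c_1\rho^2$, in the $C^{q-1}$ norm, of a matrix-valued polynomial $P$ of degree at most $q-2$. For small $\rho$, the $C^{q-1}$ norm of $P$ is therefore at least $\rho/2$.

Such polynomials form a finite-dimensional space, so there is $c_2=c_2(q,d)>0$ such that $\|P\|\geq c_2\rho$ on a subset of the unit ball of volume at least $c_2$. If $\rho$ is small, then $\|D\sigma_n\|\geq c_2\rho/2$ on this subset. Undoing the rescaling proves the lemma with $c=c_2\rho/2$.
\end{proof}

Now fix $\eps\in(0,1)$, and an integer $q\geq3$ with $\Lambda_0^{4/(q-1)}\leq e^{\eps/2}$. Let $M$ be a large integer, depending only on $\eps,q,d,\Lambda_0$, and put
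$$
G=g^M,\qquad\Lambda=\Lambda_0^M,\qquad\beta=\eps M.
$$
Let $\delta<1$ be a power of two so small that $G$ is defined on the closed $3\delta$-neighbourhood of $K$ and satisfies there
\begin{equation}\label{delta}
\|DG\|<\Lambda,\qquad\|(DG)^{-1}\|<\Lambda,\qquad\delta^{j-1}\|D^jG\|<1\quad(2\leq j\leq q).
\end{equation}

A \emph{cell} is a half-open dyadic interval in $\R$ or a half-open dyadic square in $\C$, according to $\K$. We write $|I|$ for its sidelength. Let $\sigma:I\to\K^d$ be smooth, and holomorphic if $\K=\C$, with non-vanishing derivative. Its \emph{size} on $I$ is $|I|\sup_I|\sigma'|$, and it is \emph{tame} on $I$ if
$$
|I|^{j-1}\sup_I|\sigma^{(j)}|\leq\tfrac14\inf_I|\sigma'|\qquad(2\leq j\leq q).
$$
Tameness passes to subcells. It implies that $\sigma'$ varies on $I$ by at most $\frac12\inf_I|\sigma'|$, whence
\begin{equation}\label{tame}
\sup_I|\sigma'|\leq\tfrac32\inf_I|\sigma'|,\qquad|\sigma(z)-\sigma(w)|\geq\tfrac12|z-w|\inf_I|\sigma'|\quad(z,w\in I).
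\end{equation}

\begin{lemma}\label{cut}
Suppose that $\sigma$ is tame on $I$, has size at most $\delta$, and passes within $\delta$ of $K$. Then $I$ has a partition into at most $e^\beta$ cells on each of which $G\circ\sigma$ is tame.
\end{lemma}

\begin{proof}
Here all constants depend only on $q$ and $d$. Rescale so that $|I|=1$, and put $u=(G\circ\sigma)'/\sup_I|\sigma'|$. By \eqref{delta}, \eqref{tame} and the chain rule,
$$
|u|\geq\frac1{2\Lambda},\qquad|u^{(j)}|\leq c_1\Lambda\quad(0\leq j\leq q-1).
$$
We seek cells $J$ with $|J|^j\sup_J|u^{(j)}|\leq\frac14\inf_J|u|$ for $1\leq j\leq q-1$. Call these cells \emph{good}. Every cell with $|J|\leq(8c_1\Lambda^2)^{-1}$ is good.

Let $\rho$ be the largest power of two with $c_1\Lambda\rho^{q-1}\leq1/(100\Lambda)$. Divide $I$ into cells of side $\rho$; there are $O(\Lambda^{4/(q-1)})$ of them. Fix one, and let $P$ be the Taylor polynomial of $u$ of degree $q-2$ at its centre. On this cell,
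$$
\rho^j|(u-P)^{(j)}|\leq\frac1{100\Lambda}\leq\frac{|u|}{50}\qquad(0\leq j\leq q-1).
$$
Let $Z\subset\C$ be the set of zeros of those coordinates of $P$ which do not vanish identically. It has at most $dq$ points, and factorising the coordinates shows that $|P^{(j)}(z)|\leq(q/\dist(z,Z))^j|P(z)|$.

If a subcell $J$ satisfies $\dist(J,Z)\geq100q|J|$, it follows that $|J|^j|u^{(j)}|\leq|u|/25$ on $J$ for $1\leq j\leq q-1$. The case $j=1$ gives $\sup_J|u|\leq2\inf_J|u|$, and so $J$ is good. Thus each dyadic generation contains $O(1)$ subcells which are not good, and only $O(\log\Lambda)$ generations contain any. Subdividing until all cells are good, we obtain in total $O(\Lambda^{4/(q-1)}\log\Lambda)$ cells. This is at most $e^\beta$ for large $M$.
\end{proof}

Let $\mathbb S$ be the unit sphere of $\K^d$. For $x$ near $K$, $v\in\mathbb S$ and an integer $L\geq1$, put
\begin{gather*}
\widehat G(x,v)=\Big(Gx,\frac{DG(x)v}{|DG(x)v|}\Big),\qquad\varphi(x,v)=\log|DG(x)v|,\\
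\psi(x,v)=\max\Big\{0,\ \beta-\frac1L\log|DG^L(x)v|\Big\}.
\end{gather*}
The function $\psi$ penalises directions which fail to grow. Set
$$
A=\frac{4d\log\Lambda}{\beta},\qquad\Psi=t\varphi+A\psi,\qquad\Psi_p=\sum_{k=0}^{p-1}\Psi\circ\widehat G^k.
$$
The next lemma is the only place where the definition of $t$ is used.

\begin{lemma}\label{code}
For each $L$ there are an integer $p\geq1$, a finite set $\mathcal E\subset K\times\mathbb S$ and a neighbourhood $W$ of $K$ with the following properties. First,
\begin{equation}\label{kraft}
\sum_{\xi\in\mathcal E}e^{-\Psi_p(\xi)}\leq e^p.
\end{equation}
Secondly, if $(y,v)\in W\times\mathbb S$, then $\dist(G^ky,K)<\delta$ for $0\leq k\leq p+L$, and some $\xi=(x,w)\in\mathcal E$ satisfies
\begin{equation}\label{shadow}
|G^ky-G^kx|<\delta\quad(0\leq k<p),\qquad\Psi_p(\xi)<\Psi_p(y,v)+p.
\end{equation}
\end{lemma}

\begin{proof}
Let $\widehat\mu$ be an ergodic measure for $\widehat G$ on $K\times\mathbb S$, and let $\mu$ be its projection to $K$. Finitely many real hyperplanes cut $\mathbb S$ into pieces as small as we like. Their preimages under $DG^k(x)$, for $k<n$, are $O(n)$ hyperplanes, and these cut $\mathbb S$ into polynomially many pieces. So the fibres have zero topological entropy, and $h(\widehat G,\widehat\mu)=h(G,\mu)$ by \cite{LW}.

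By the theorems of Birkhoff and Oseledets, $\lambda=\int\varphi\,d\widehat\mu$ is a Lyapunov exponent of $(G,\mu)$. The average of $\mu$ over $M$ iterates of $g$ is ergodic for $g$, with entropy and exponents those of $(G,\mu)$ divided by $M$. So if $\lambda>0$, the definition of $t$ gives $h(G,\mu)\leq t\lambda\leq\int\Psi\,d\widehat\mu$. If $\lambda\leq0$, then $\int\psi\,d\widehat\mu\geq\beta-\lambda\geq\beta$, and so
$$
\int\Psi\,d\widehat\mu\geq(4d-t)\log\Lambda\geq\kappa d\log\Lambda\geq h(G,\mu).
$$
By the variational principle \cite[Chapter 9]{Walters}, the topological pressure of $-\Psi$ on $K\times\mathbb S$ is at most zero.

Choose $\eta<\delta$ so that $\Psi$ differs by less than $1$ at any two points of $K\times\mathbb S$ within distance $\eta$. Let $\mathcal E$ be a maximal $(p,\eta)$-separated subset of $K\times\mathbb S$. The pressure bound gives \eqref{kraft} for large $p$, and maximality gives \eqref{shadow} for $y\in K$. The inequalities in the second assertion are strict and involve finitely many iterates, so by compactness they hold for $y$ in a neighbourhood of $K$.
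\end{proof}

\subsection{Covering lines}

\begin{proposition}\label{lines}
For each $\eps\in(0,1)$ there are a bounded open neighbourhood $V$ of $K$ and a constant $c$ with the following property. For every line $\gamma(z)=y_0+zv$, where $z\in\K$ and $v\in\mathbb S$, every $n\geq0$ and every $r\in(0,1)$, the set
$$
\{z\in\K:\ \gamma(z)\in V_n,\ |Dg^n(\gamma(z))v|\geq1/r\}
$$
can be covered by $ce^{4\eps n}r^{-t}$ balls of radius $r$. The same $V$, $c$ and $t$ serve for all maps in a $C^\infty$ neighbourhood of $g$.
\end{proposition}

\begin{proof}
\emph{Choice of scales.} Put $\Theta=t\log\Lambda+A(\beta+\log\Lambda)$, which bounds $|\Psi|$ whatever the value of $L$, and fix an integer $H\geq\Theta$. We define $L_0<L_1<\dots<L_H$, starting from $L_0=1$. Given $L_{i-1}$, choose an integer
\begin{equation}\label{chooseL}
L\geq L_{i-1}+A\big(L_{i-1}(\beta+\log\Lambda)+2\big),
\end{equation}
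take $p,\mathcal E,W$ from Lemma \ref{code}, and choose an integer
\begin{equation}\label{chooseLi}
L_i\geq(L+p)\Theta+2t+2p.
\end{equation}
We call $L,p,\mathcal E,\psi,\Psi$ the \emph{data of level $i$}. Let $V$ be a bounded open neighbourhood of $K$ which lies in all $H$ sets $W$ and on which $\|Dg\|<\Lambda_0$.

At the cost of a constant, we may round $n$ down to a multiple $MN$ of $M$ and replace $r$ by $\Lambda r$. We may also assume $r<\delta$, since $V$ is bounded.

\emph{Nested cells.} Let $z$ belong to the set to be covered. Write $y=\gamma(z)$ and $S_k=\log|DG^k(y)v|$. We define cells $I_0\supset I_1\supset\dots\supset I_N$ containing $z$ such that $G^k\circ\gamma$ is tame on $I_k$ with size at most $\delta$. The cell $I_0$ has side $\delta$, and there are boundedly many possibilities for it.

Given $I_{k-1}$, take the partition from Lemma \ref{cut} for $\sigma=G^{k-1}\circ\gamma$. Refine it by the partition of $I_{k-1}$ into equal cells of side between $\frac12e^{-\beta}|I_{k-1}|$ and $e^{-\beta}|I_{k-1}|$. The result depends only on $k$ and $I_{k-1}$, and has at most $e^\beta+4e^{2\beta}\leq e^{3\beta}$ cells. Let $J_k$ be the one containing $z$. Let $I_k$ be the largest subcell of $J_k$ which contains $z$ and on which $G^k\circ\gamma$ has size at most $\delta$. Call the time $k\geq1$ \emph{active} if $I_k\neq J_k$.

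We always have $|I_k|e^{S_k}\leq\delta$. If $k$ is active, the size on the dyadic parent of $I_k$ exceeds $\delta$, so $|I_k|e^{S_k}>\delta/3$ by \eqref{tame}. Since $|I_k|\leq e^{-\beta(k-j)}|I_j|$, it follows that
\begin{equation}\label{record}
S_k-S_j\geq\beta(k-j)-2\qquad\text{if $k$ is active and }0\leq j\leq k.
\end{equation}

There is also an absolute constant $c_0$ with the following property.
\begin{quote}
$(\ast)$ If $k$ is active, and we know $J_k$ and a ball of radius $\delta$ containing $G^ky$, then there are at most $c_0$ possibilities for $I_k$.
\end{quote}
Indeed, let $\theta=\inf_{J_k}|(G^k\circ\gamma)'|$. By \eqref{t ame-placeholder}\hspace{0pt}$\!$, the points of $J_k$ mapped into the ball form a set of diameter at most $4\delta/\theta$. The cell $I_k$ meets this set and has side between $2\delta/(9\theta)$ and $\delta/\theta$.

As $|I_N|\leq\delta e^{-S_N}\leq r$, there is a first $m\in[1,N]$ with $|I_m|\leq r$. For $1\leq k\leq m$ we have $e^{S_{k-1}}\leq\delta/|I_{k-1}|<1/r$, and hence
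\begin{equation}\label{height}
S_k\leq\log(\Lambda/r).
\end{equation}
It suffices to count the cells $I_m$ which can occur. There are at most $N2^N$ choices for $m$ and the set of active times in $[1,m]$, and we now fix both.

\emph{Runs.} A \emph{gap} is the interval between two consecutive active times. The gaps have total length at most $N$. So for some $i\in\{1,\dots,H\}$, the gaps with length in $(L_{i-1},L_i]$ have total length at most $N/H$. From now on we use the data of this level $i$.

Break the sequence of active times at every gap longer than $L_i$. This produces $R\leq1+N/L_i$ \emph{runs}. Cover each run, with first time $a$ and last time $b$, by consecutive \emph{blocks} of $p$ times, starting at $a$ and stopping once $b$ is covered. The total number $\nu$ of blocks satisfies $p\nu\leq N+pR$.

We claim that
\begin{equation}\label{cost}
\sum_{k\text{ in a block}}\Psi(\widehat G^k(y,v))\leq t\log(\Lambda/r)+2N+R\big((L+p)\Theta+2t\big),
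\end{equation}
where the sum is taken run by run. The sum of $\varphi$ over the times $a\leq k<b$ of one run is $S_b-S_a$. By \eqref{record}, $S_k$ drops by at most $2$ between time $0$ and the first run, and between one run and the next. With \eqref{height}, this gives
$$
\sum_{\text{runs}}(S_b-S_a)\leq\log(\Lambda/r)+2R.
$$

Next consider $\psi$ at a time $k$ with $a\leq k\leq b-L$. Let $k'$ be the last active time not exceeding $k+L$. If $k+L-k'\leq L_{i-1}$, then $k'\geq k$, and \eqref{record} gives
$$
S_{k+L}-S_k\geq\beta(L-L_{i-1})-2-L_{i-1}\log\Lambda.
$$
By \eqref{chooseL}, $A\psi\leq1$ at such a time. Otherwise $k+L$ lies inside a gap with length in $(L_{i-1},L_i]$. This happens for at most $N/H$ times $k$ in total, and $A\psi\leq\Theta\leq H$ at each of them. So the times with $a\leq k\leq b-L$ contribute at most $2N$ to the sum of $A\psi$. The terms not yet counted involve at most $L+p$ times in each run, which proves \eqref{cost}.

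\emph{Counting.} For each block, with first time $k$, apply Lemma \ref{code} to $\widehat G^k(y,v)$. This is possible because $G^ky\in V$. We obtain a sequence $\xi_1,\dots,\xi_\nu\in\mathcal E$ with $\sum_j\Psi_p(\xi_j)\leq T$, where $T$ is $p\nu$ plus the right-hand side of \eqref{cost}. By \eqref{kraft} and \eqref{chooseLi}, the number of such sequences is at most
$$
e^T\Big(\sum_{\xi\in\mathcal E}e^{-\Psi_p(\xi)}\Big)^\nu\leq e^{T+p\nu}\leq(\Lambda/r)^te^{4N+RL_i}\leq(\Lambda/r)^te^{5N+L_H}.
$$
Every active time $k\leq m$ lies in a block, so by \eqref{shadow} the sequence specifies a ball of radius $\delta$ containing $G^ky$. Given the sequence and $I_{k-1}$, there are at most $e^{3\beta}$ choices for $J_k$. Then $I_k=J_k$ if $k$ is not active, and $(\ast)$ applies if it is. The number of possible cells $I_m$ is therefore at most a constant times
$$
N2^N\,r^{-t}e^{5N}(c_0e^{3\beta})^N\leq r^{-t}e^{4\beta N},
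$$
provided $M$ was chosen with $e^\beta\geq4c_0e^5$. Since $\beta N\leq\eps n$, this is the required bound.

Finally, we have used only the bound on $\|Dg\|$ in $V$, the inequalities \eqref{delta}, and the conclusions of Lemma \ref{code} at finitely many levels. After shrinking $V$, these persist for maps close to $g$, if we keep the original sets $\mathcal E$, their orbits and their weights $\Psi_p(\xi)$. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

Let $0<\eps<\min\{1,\omega/2\}$. Take $V$ from Proposition \ref{lines}, and then $c$ from Lemma \ref{balls}. For small $r$, put $n_0=(3/\omega)\log(1/r)$ and
$$
E=\bigcup_{n\leq n_0}\{y\in V_n:\|Dg^n(y)\|\geq c/r\}.
$$
If $\|Dg^n(y)\|\geq c/r$, then $|Dg^n(y)v|\geq c/(r\sqrt d)$ for some standard basis vector $v$. Apply Proposition \ref{lines} to all lines parallel to each of these vectors. By Fubini's theorem,
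$$
\vol E\leq c'(n_0+1)e^{4\eps n_0}r^{\kappa-t},
$$
with $c'$ independent of $r$. By Lemma \ref{balls}, every ball of radius $r$ centred in $K$ meets $E$ in volume at least $c(re^{-\eps n_0})^{\kappa d}$. Applying this to a maximal disjoint family of such balls, we get
$$
N_{2r}(K)\leq\frac{c'}{c}(n_0+1)e^{(4+\kappa d)\eps n_0}r^{-\kappa(d-1)-t}.
$$
Hence
\begin{equation}\label{final}
\ubd K\leq\kappa(d-1)+t+\frac{3(4+\kappa d)\eps}{\omega},
\end{equation}
and we let $\eps\to0$. \hfill$\square$

\section{Proof of Theorem \ref{continua}}

We first prove a lower bound which will also be used in the next section. Let $T$ be a $C^1$ diffeomorphism between open subsets of a Euclidean space, and let $K$ be compact with $T(K)\subset K$. For $x\in K$, put
$$
W_\delta(T,x)=\{y\in K:|T^ky-T^kx|\leq\delta\text{ for all }k\geq0\}.
$$

\begin{lemma}\label{lower}
Let $\mu$ be an ergodic measure for $T$ on $K$ with entropy $h>0$ and largest Lyapunov exponent $\lambda>0$. Suppose that, for every $\delta>0$ and $\mu$-almost every $x$, the projection of $W_\delta(T,x)$ to some coordinate $m$-plane has non-empty interior. Then $\hd K\geq m+h/\lambda$.
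\end{lemma}

\begin{proof}
Let $0<\eps<h/2$, and choose $M$ with $\int\log\|DT^M\|\,d\mu\leq M(\lambda+\eps)$. Put $G=T^M$. One of the finitely many $G$-ergodic components $\nu$ of $\mu$ satisfies the same inequality, and $h(G,\nu)=Mh$. Write
$$
B_n(x,\delta)=\{x'\in K:|G^jx'-G^jx|\leq\delta\text{ for }0\leq j<n\}.
$$
The Brin--Katok theorem \cite{BK} states that, for $\nu$-almost every $x$, the quantity $\liminf_n-\frac1n\log\nu(B_n(x,\delta))$ tends to $Mh$ as $\delta\to0$.

Take $\delta$ small, so that in particular $\|DG(y)\|\leq e^{\eps M}\|DG(x)\|$ whenever $x\in K$ and $|y-x|\leq2\delta$. By Brin--Katok, Birkhoff's theorem and the hypothesis, there are a set $Z$ with $\nu(Z)>0$, a constant $c\geq1$, a coordinate projection $\pi$ onto $\R^m$ and an open cube $Q\subset\R^m$ such that, for all $x\in Z$ and $n\geq1$,
\begin{gather*}
Q\subset\pi(W_\delta(T,x)),\qquad\nu(B_n(x,3\delta))\leq ce^{-nM(h-2\eps)},\\
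\prod_{j<n}\|DG(G^jx)\|\leq ce^{nM(\lambda+2\eps)}.
\end{gather*}

Fix $u\in Q$, and for each $x\in Z$ choose $y(x)\in W_\delta(T,x)\cap\pi^{-1}(u)$. Suppose that $|y(x)-y(x')|\leq r$, with $r$ small. By induction on $j$ and the mean value inequality,
$$
|G^jy(x)-G^jy(x')|\leq cre^{jM(\lambda+3\eps)}
$$
for as long as the right-hand side is at most $\delta$. Hence $x'\in B_n(x,3\delta)$, where
$$
n=\left\lfloor\frac{\log(\delta/(cr))}{M(\lambda+3\eps)}\right\rfloor.
$$
So for any set $E$ of diameter at most $r$, the set $\{x\in Z:y(x)\in E\}$ has outer $\nu$-measure at most $c'r^\alpha$, where $\alpha=(h-2\eps)/(\lambda+3\eps)$. Summing over a cover of $K\cap\pi^{-1}(u)$ gives
$$
\mathcal H^\alpha(K\cap\pi^{-1}(u))\geq\nu(Z)/c'\qquad\text{for all }u\in Q.
$$
The upper integral of the left-hand side over $u$ is at most a constant times $\mathcal H^{m+\alpha}(K)$, by \cite[Theorem 7.7]{Mattila}. Thus $\hd K\geq m+\alpha$, and we let $\eps\to0$.
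\end{proof}

Now let $f$ and $K$ be as in Theorem \ref{continua}, and let $g=f^{-1}$. The next lemma adapts to non-uniform hyperbolicity an argument used by Ma\~n\'e \cite{Mane} for expansive homeomorphisms.

\begin{lemma}\label{dichotomy}
Let $\mu$ be an ergodic measure on $K$ with $\lambda_1>0>\lambda_2$. There is $T\in\{f,g\}$ such that, for every $\delta>0$ and $\mu$-almost every $x$, the set $W_\delta(T,x)$ contains a non-trivial continuum through $x$.
\end{lemma}

\begin{proof}
The sets $W_\delta$ increase with $\delta$, so it suffices to find $T$ for each fixed $\delta<\frac12\diam K$.

Let $\lambda=\frac12\min\{\lambda_1,|\lambda_2|\}$. The Oseledets--Pesin reduction theorem and the tempering lemma \cite[Section S.2]{KM} give, on an invariant set of full measure, measurable invertible matrices $Q(x)$ and a measurable function $\ell\geq1$ with the following properties. The matrix $Q(fx)Df(x)Q(x)^{-1}$ is diagonal, its first entry has modulus at least $e^\lambda$ and its second has modulus at most $e^{-\lambda}$. Also $\|Q(x)^{\pm1}\|\leq\ell(x)$ and $\ell(f^{\pm1}x)\leq e^{\lambda/10}\ell(x)$.

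For a large constant $\Gamma$, define norms $\|w\|_x=\Gamma\ell(x)^3|Q(x)w|_\infty$. Since $|w|\leq2\|w\|_x/(\Gamma\ell(x)^2)$, the box $R_x=\{y:\|y-x\|_x\leq1\}$ lies in $B(x,\delta)$. One of $Df(x)$ and $Dg(x)$ expands the norm of $w$ by at least $e^{7\lambda/10}$, according to which coordinate of $Q(x)w$ is larger. In these norms, the Taylor remainders of $f$ and $g$ are $O(\|w\|_x^2/\Gamma)$. For large $\Gamma$ it follows that
\begin{equation}\label{maxprinciple}
\max\{\|fy-fx\|_{fx},\ \|gy-gx\|_{gx}\}>\|y-x\|_x\qquad(y\in R_x\setminus\{x\}).
\end{equation}

Choose $\rho>0$ so that $Z=\{x:B(x,\rho)\subset R_x\}$ has measure greater than $3/4$. Let $E_n(T)$ be the set of $x\in K$ lying in a continuum $Y\subset K$ with $\diam Y\geq\rho$ and $T^jY\subset B(T^jx,\delta)$ for $0\leq j\leq n$, where the balls are closed. The continua in $K$ form a compact space in the Hausdorff metric, so the sets $E_n(T)$ are closed. They decrease with $n$.

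Let $x\in f^{-n}Z\cap f^nZ$, and consider
$$
F=\{y\in K:f^ky\in R_{f^kx}\text{ for }|k|\leq n\}.
$$
This is a closed proper subset of the continuum $K$. By the boundary bumping theorem \cite[Chapter V]{Nadler}, the component $Y$ of $F$ containing $x$ meets the boundary of $F$ in $K$. At a point $y$ where it does so, $\max_{|k|\leq n}\|f^ky-f^kx\|_{f^kx}=1$. By \eqref{maxprinciple}, the maximum is attained at $k=n$ or $k=-n$. In the first case $f^nY$ shows that $f^nx\in E_n(g)$, and in the second $f^{-n}Y$ shows that $f^{-n}x\in E_n(f)$.

Therefore $\mu(E_n(g))+\mu(E_n(f))\geq1/2$ for all $n$, and $\bigcap_nE_n(T)$ has positive measure for some $T\in\{f,g\}$. By compactness, for $x$ in this intersection $W_\delta(T,x)$ contains a non-trivial continuum through $x$. The set of all $x$ with this property is an $F_\sigma$ set which $T$ maps into itself. By ergodicity it has full measure.
\end{proof}

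We can now complete the proof. Theorem \ref{upper} gives $\ubd K\leq s(K)$, and $\hd K\geq1$ because $K$ is a non-trivial continuum. Let $\mu$ be ergodic with $h(\mu)>0$. Ruelle's inequality and dissipation give $0<\lambda_1<|\lambda_2|=\chi(\mu)$.

One of the two coordinate projections of a non-trivial planar continuum contains an interval. So Lemma \ref{lower} applies, with $m=1$, to the map $T$ of Lemma \ref{dichotomy}. The largest exponent of $T$ is $\lambda_1$ or $|\lambda_2|$, and in either case $\hd K\geq1+h(\mu)/\chi(\mu)$. Taking the supremum over $\mu$ gives $\hd K\geq s(K)$. \hfill$\square$

\section{Proof of Theorem \ref{saturated}}

By Theorem \ref{upper}, it suffices to bound $\hd K$ from below. Let $g=f^{-1}$ and let $\mu$ be an ergodic measure on $K$ with $h(\mu)>0$. It is carried by $K_\infty$, and has a positive exponent by Ruelle's inequality.

Pesin's unstable manifold theorem \cite{BP} gives, for $\mu$-almost every $x$, a $C^1$ disc $Y_x$ through $x$ which is tangent to the unstable Oseledets subspace $E^u(x)$ and satisfies
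$$
|g^ky-g^kx|\leq c(x)|y-x|\qquad(y\in Y_x,\ k\geq0).
$$
Since $K$ is saturated, for every $\delta>0$ the set $W_\delta(g,x)$ contains a neighbourhood of $x$ in $Y_x$. We will use the fact that a $C^1$ disc of dimension $m$ has a projection with non-empty interior to some coordinate $m$-plane.

In case (1), the disc $Y_x$ has real dimension $\kappa$, and the only positive exponent of $g$ is $\chi(\mu)$. Lemma \ref{lower} with $m=\kappa$ gives $\hd K\geq\kappa+h(\mu)/\chi(\mu)$.

In case (2), let $X$ be the vector field and $(\Phi_u)$ its local flow. As $h(\mu)>0$, almost no point is an equilibrium. The identity $Df^n(x)X(x)=X(f^nx)$ and Poincar\'e recurrence show that $X(x)$ has exponent zero. The exponents are therefore $\lambda_1>0=\lambda_2>\lambda_3=-\chi(\mu)$, and $X(x)\notin E^u(x)$.

Hence the points $\Phi_u(y)$, with $|u|$ small and $y\in Y_x$ close to $x$, form a two-dimensional $C^1$ disc. Since $g^k\Phi_u(y)=\Phi_u(g^ky)$ and $K$ is saturated, a small enough such disc lies in $W_\delta(g,x)$. Lemma \ref{lower} with $m=2$ gives $\hd K\geq2+h(\mu)/\chi(\mu)$.

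In both cases, taking the supremum over $\mu$ gives $\hd K\geq s(K)$. \hfill$\square$

\section{Proof of Proposition \ref{continuity}}

The set $\A_f=\bigcap_nf^n(B)$ is a continuum. By Theorem \ref{continua}, the function in question is $1+\tau(\A_f)$, and this is also true when $\A_f$ is a point. Fix $f$, and let $\tilde f$ denote a map close to it.

We have $\tau(\A_f)<1$ by Corollary \ref{explicit}. Given a small $\eps>0$, let $V$ be the neighbourhood of $\A_f$ from Proposition \ref{lines}. Since $f^n(B)\subset V$ for some $n$, we have $\A_{\tilde f}\subset V$. Moreover, Proposition \ref{lines} holds for $\tilde f^{-1}$ with the same $V$ and with $t=\tau(\A_f)$. The constant $\omega$ may be chosen independently of $\tilde f$ and $\eps$. Applying Lemma \ref{balls} to $\A_{\tilde f}$ and repeating the derivation of \eqref{final}, we obtain
$$
\ubd\A_{\tilde f}\leq1+\tau(\A_f)+18\eps/\omega.
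$$
This proves upper semicontinuity.

For lower semicontinuity, let $\mu$ be an ergodic measure on $\A_f$ with $h(\mu)>0$, and let $0<\eps<h(\mu)$. Katok's theorem (see \cite[Section S.5]{KM} and \cite{ACW}) gives a horseshoe in any neighbourhood of the support of $\mu$ with the following properties: its entropy exceeds $h(\mu)-\eps$, and the exponents of all its ergodic measures are within $\eps$ of those of $\mu$. Take it inside $\operatorname{int}B$.

The horseshoe has a continuation for $\tilde f$, which lies in $\A_{\tilde f}$, has the same entropy, and has exponents within $2\eps$ of those of $\mu$. Its measure of maximal entropy shows that
$$
\tau(\A_{\tilde f})\geq\frac{h(\mu)-\eps}{\chi(\mu)+2\eps}.
$$
Since $\mu$ and $\eps$ were arbitrary, the result follows. \hfill$\square$

\medskip
\noindent\emph{Correction.} The unresolved cross-reference in the proof of $(\ast)$, within Proposition \ref{lines}, should read \eqref{tame}.

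\end{document}
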